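\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}\newcommand{\sL}{\mathsf L}
\newcommand{\Mbar}{\overline{\mathcal M}}\newcommand{\dbar}{\bar\partial}
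\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Optimal regularity of virtual neighbourhoods for stable maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chen, Li and Wang constructed a smooth virtual system for the moduli space of pseudo-holomorphic spheres, assuming that no bubbling occurs. We drop this assumption, allow every genus, and determine the exact regularity in the complex gluing parameters $t_j$. The moduli space of stable maps has a single virtual neighbourhood whose coordinate changes, section and evaluation maps are $C^\infty$ functions of $t_j$, $t_j\log|t_j|$ and the remaining coordinates. This is optimal in two ways. The first logarithmic term is given by the Nijenhuis tensor, so gluing is always differentiable in $t_j$ only if $J$ is integrable. Moreover, the expansion can diverge when $J$ is real analytic.
\end{abstract}

\maketitle
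\tableofcontents

\section{Introduction and statements of main theorems}

Gromov's theory \cite{Gr} attaches to a closed symplectic manifold $(X^{2m},\omega)$ with a smooth tame almost complex structure $J$ the compact moduli spaces $\Mbar=\Mbar_{g,n}(X,A,J)$ of stable maps. They are usually singular. Ruan \cite{Ru} proposed to present $\Mbar$ as the zero set of a section of a vector bundle over a finite dimensional $C^1$-orbifold, and called such a presentation a {\bf virtual neighbourhood}. There are two analytic obstacles: the reparametrization of maps, and the gluing of nodes.

Chen, Li and Wang \cite{CLW} dealt with the first obstacle for spheres. Their main theorem, Theorem D, gives a finite system of smooth virtual neighbourhoods for $\mathcal M_{0,0}(X,A,J)$ when this space is compact without nodal curves. The present paper concerns the second obstacle. Near a node the domains are the curves $xy=t$, and the question is how solutions depend on $t$ at $t=0$.

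Much has been proved since. Building on Siebert \cite{Sie}, Abouzaid--McLean--Smith \cite{AMS1,AMS2} and Hirschi--Swaminathan \cite{HS} obtained a single virtual neighbourhood, or global Kuranishi chart, in every genus. It is smooth along the fibres of a map to a space of curves, with continuous dependence on $t$ (see \cite{Sw}), and a smooth structure is then supplied by abstract smoothing theory. Another approach changes the coordinate $|t|$ by a gluing profile, as in Fukaya--Oh--Ohta--Ono \cite{FOOO} and Hofer--Wysocki--Zehnder \cite{HWZ}; see also \cite{Cas,LS,Pard}. In the coordinate $t$ itself, the strongest result we know is due to Parker \cite{Park}: all logarithmic derivatives converge at the rate $|t|^\delta$ for every $\delta<1$. For integrable $J$, Robbin--Ruan--Salamon \cite{RRS} showed that the dependence is holomorphic. For non-integrable $J$, the introduction of \cite{FOOO} suggests that smoothness in $t$ fails.

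We prove that it does fail, and that the failure is accounted for by the single function
\[
\tau(t)=t\log|t|,\qquad \tau(0)=0.
\]
Call a function {\bf $\tau$-smooth} if it is locally a $C^\infty$ function of the gluing parameters $t_j$, of the $\tau(t_j)$, and of the other coordinates. Our analytic result concerns the neck $\cA_t=\{xy=t,\ |x|,|y|\le1\}$. A small pseudo-holomorphic map on $\cA_t$ is determined by the holomorphic half $\xi$ of the Fourier coefficients of its boundary values.

\medskip\noindent{\bf Theorem A} (Theorem \ref{neck}) {\em For every smooth almost complex structure, the boundary values of this map are $F(t,t\log|t|,\xi)$, where $F$ is a $C^\infty$ map of Banach spaces.}\medskip

Next let $\cC\to B$ be a family of nodal curves. Add to the Cauchy--Riemann equation a finite dimensional space of perturbations supported away from the nodes.

\medskip\noindent{\bf Theorem B} (Theorem \ref{local}) {\em The space of regular solutions is canonically a $\tau$-smooth manifold over $B$. Evaluation at smooth points of the domain is $\tau$-smooth.}\medskip

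The main theorem assembles these spaces into one virtual neighbourhood.

\medskip\noindent{\bf Theorem C} (Theorem \ref{global}) {\em For all $X,J,g,n,A$ there are a unitary group $G$, a $\tau$-smooth $G$-manifold $\cT$ of perturbed solutions with finite stabilizers, a representation $\mathbf E$, and an equivariant $\tau$-smooth map $\sigma:\cT\to\mathbf E$, such that
\begin{enumerate}
\item $\sigma^{-1}(0)/G$ is homeomorphic to $\Mbar$, and the stabilizers are the automorphism groups of the stable maps;
\item $\dim\cT-\dim G-\dim\mathbf E=2\big((m-3)(1-g)+n+c_1(A)\big)$;
\item the evaluation map to $X^n$, and the stabilization map to $\Mbar_{g,n}$ when $2g-2+n>0$, extend to invariant $\tau$-smooth maps on $\cT$.
\end{enumerate}
Moreover, $\cT$ has a canonical $C^\infty$ structure in which the action and all these maps are smooth.}\medskip

Thus the virtual orbifold system of \cite{CLW} can be replaced by one smooth chart, with no hypothesis on bubbling or genus. The regularity in Theorems A--C cannot be improved. Write $N$ for the Nijenhuis tensor, and $a_\pm$ for the derivatives of a solution along the two branches of a node.

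\medskip\noindent{\bf Theorem D} (Theorems \ref{lower}, \ref{iff} and \ref{diverge}) {\em
\begin{enumerate}
\item If $N(a_+,a_-)\ne0$, then every nearby solution with gluing parameter $t$ differs from the nodal solution by at least $c|t|\log(1/|t|)$ somewhere on two fixed annuli.
\item The spaces of regular solutions with target $X$ all admit $C^1$ structures, with submersive projection to $B$ and $C^1$ evaluation, if and only if $J$ is integrable. For $X=\C\PP^2$ the unperturbed moduli space of conics already detects this.
\item There is a real analytic $J$ for which $F$ cannot be chosen real analytic.
\end{enumerate}}\medskip

So $|t|\log(1/|t|)$ is the exact modulus of continuity of gluing, and Parker's rate does not extend to $\delta=1$.

Several tools are borrowed. The decomposition of boundary values is that of \cite{RRS}. The framings, the base of projective curves and the equivariant perturbations in Section \ref{s4} adapt \cite{AMS1,AMS2,HS}. The averaging over a proper action goes back to Palais \cite{Pal}, and gluing profiles come from \cite{FOOO,HWZ}. The new points are the expansion to all orders, its leading coefficient, and their consequences. We treat closed curves only. We do not revisit orientations or the independence of Gromov--Witten invariants from auxiliary choices; for these topics see \cite{AMS2,HS}.

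Section \ref{s2} introduces $\tau$-smooth manifolds and a criterion for $\tau$-smoothness. Section \ref{s3} proves Theorem A. Section \ref{s4} carries out the local and global stabilizations which give Theorems B and C. Section \ref{s5} proves Theorem D.

\section{Theory of $\tau$-smooth manifolds}\label{s2}

\subsection{Basic definitions}

Let $B$ be a complex manifold with a normal crossing divisor $\Delta$. Holomorphic coordinates $b=(t_1,\dots,t_k,z)$ are {\em adapted} if $\Delta=\{t_1\cdots t_k=0\}$.

\begin{definition}
A map $f(b,\eta)$, with $\eta$ in a manifold or a Banach space, is {\em $\tau$-smooth} if locally
\[
f(b,\eta)=F\big(b,\tau(t_1),\dots,\tau(t_k),\eta\big)\qquad\text{with } F\in C^\infty .
\]
A {\em $\tau$-smooth manifold over $B$} is a second countable Hausdorff space $\cT\to B$ with an atlas of charts $(b,\eta)$ in $B\times\R^r$ whose transition maps are $\tau$-smooth.
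\end{definition}

A change of adapted coordinates permutes the vanishing $t_j$ and multiplies them by holomorphic units $f$. Since $\tau(ft)=f\tau(t)+ft\log|f|$, the definition does not depend on the coordinates. Substituting a $\tau$-smooth map for $\eta$ preserves $\tau$-smoothness.

Suppose that a complex Lie group acts holomorphically on $(B,\Delta)$. A lift to $\cT$ of the action of a Lie subgroup is called $\tau$-smooth if $\eta(\gamma z)$ is $\tau$-smooth in $(\gamma,z)$.

\begin{proposition}\label{smoothing}
A $\tau$-smooth manifold has a canonical $C^\infty$ structure in which all $\tau$-smooth maps to manifolds and all $\tau$-smooth actions are smooth.
\end{proposition}

\begin{proof}
Replace $t_j$ by the coordinate $w_j$ with $t_j=e^{-1/|w_j|^2}w_j/|w_j|$. Both $t_j$ and $\tau(t_j)$ are smooth functions of $w_j$. The change $t_j\mapsto ft_j$ becomes
\[
w_j\mapsto w_j\,\frac f{|f|}\,\big(1-|w_j|^2\log|f|\big)^{-1/2}.
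\]
This is smooth in the new coordinates, and in any parameters on which $f$ depends.
\end{proof}

\subsection{From expansions to $\tau$-smooth maps}

An {\em elementary monomial of order $k$} is a real function
\[
\varphi(t)=(\operatorname{Re}t)^i(\operatorname{Im}t)^j(\log|t|)^c,\qquad i+j=k,\quad 0\le c\le k.
\]
It equals $\tilde\varphi(t,\tau(t))$ for a real homogeneous polynomial $\tilde\varphi$ of degree $k$ on $\C^2$.

\begin{lemma}\label{criterion}
Let $\Psi(t,\xi)$ be a smooth Banach space valued map, defined for $0<|t|<t_0$ and for $\xi$ in the $\epsilon$-ball of a Banach space. Assume:
\begin{enumerate}
\item[(a)] each derivative of $\Psi$ with respect to $(\log t,\xi)$ is bounded;
\item[(b)] there are bounded maps $\Psi_\varphi$ such that, for every $n$ and uniformly in $\xi$,
\[
\Psi(t,\xi)=\sum_{\operatorname{ord}\varphi\le n}\varphi(t)\Psi_\varphi(\xi)+O(|t|^{n+1/2}).
\]
\end{enumerate}
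Then there is a smooth $F$ with $F(0,0,\xi)=\Psi_1(\xi)$ and $\Psi(t,\xi)=F(t,\tau(t),\xi)$ for small $t\neq0$ and $\|\xi\|<\epsilon/2$.
\end{lemma}

\begin{proof}
We use the inequality $\|f\|_{C^j}\le C\|f\|_{C^0}^{1/2}\|f\|_{C^{2j}}^{1/2}$, where the left side is taken on a smaller concentric ball. It follows from the one variable inequality along lines, and polarization.

First we show that the coefficients are smooth. Let $\varphi$ have order $k$, and put $n=2k+2$. The span of the monomials of order at most $n$ is finite dimensional and invariant under $t\mapsto\delta t$. Choose finitely many points $t_i\neq0$ at which the values determine an element $p$ of this span. Then the $\varphi$-coefficient of $p$ equals $\sum\gamma_i(\delta)p(\delta t_i)$, where $|\gamma_i(\delta)|\le C\delta^{-k}|\log\delta|^k$ for small $\delta$. Put $S_\delta=\sum\gamma_i(\delta)\Psi(\delta t_i,\cdot)$. By (b) and (a),
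\[
\|S_\delta-\Psi_\varphi\|_{C^0}\le C\delta^{k+2},\qquad \|S_\delta\|_{C^{2j}}\le C_j\delta^{-k-1}.
\]
Hence $\|S_\delta-S_{\delta/2}\|_{C^j}\le C_j\delta^{1/2}$ on the $3\epsilon/4$-ball. So $\Psi_\varphi$ is smooth there, with bounded derivatives.

The remainder in (b) now has bounded derivatives in $(\log t,\xi)$. By interpolation, each of them is $O(|t|^{n/2})$ on the $\epsilon/2$-ball. Let $\chi$ be a cut-off function on $\C^2$ which equals $1$ near $0$. If the constants $R_\varphi$ increase fast enough, Borel's series
\[
F_0(t,\tau,\xi)=\sum_\varphi\chi(R_\varphi t,R_\varphi\tau)\,\tilde\varphi(t,\tau)\,\Psi_\varphi(\xi)
\]
converges with all derivatives. Every derivative of $\Psi-F_0(t,\tau(t),\xi)$ in $(\log t,\xi)$ is $O(|t|^{n/2})$ for all $n$. This difference therefore extends by zero to a smooth function of $(t,\xi)$. Adding it to $F_0$ gives $F$.
\end{proof}

\section{Analytical foundation for pseudo-holomorphic necks}\label{s3}

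\subsection{Uniform solvability}

Let $J$ be a smooth almost complex structure near $0\in\C^m$ with $J(0)=i$. Define a complex matrix $Q(u)$ by $Q(u)\bar v=(1-J(u)i)^{-1}(1+J(u)i)v$. Then $Q(0)=0$, and every smooth $Q$ with $Q(0)=0$ arises in this way near $0$. Extend $Q$ to $\C^m$ with compact support.

Let $|t|\le t_0=e^{-10}$. The vector field $\bar D=\bar x\partial_{\bar x}-\bar y\partial_{\bar y}$ is tangent to every neck $\cA_t$. A small map on $\cA_t$ is $J$-holomorphic exactly when
\begin{equation}\label{CR}
\cF(u):=\bar Du+Q(u)\bar D\bar u=0.
\end{equation}
For $t\ne0$, the substitution $x=e^{-s-i\theta}$ identifies $\cA_t$ with $[0,L]\times S^1$, where $L=-\log|t|$. In these coordinates $\bar D=-\frac12(\partial_s+i\partial_\theta)$. For $t=0$ we use such coordinates on both punctured discs. Taking derivatives and Sobolev norms on these cylinders, define Banach spaces $\cY_t$ and $\cX_t$ by
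\[
w=(|x|+|y|)^{1/2},\qquad \|f\|_{\cY_t}=\|f/w\|_{W^{1,2}},\qquad \|u\|_{\cX_t}=\sup|u|+\|\nabla u\|_{\cY_t}.
\]
Elements of $\cX_0$ are required to be continuous at the node. They are of class $W^{1,4}$ on each Euclidean disc.

The boundary values $\tr u=(\sum\alpha_nx^n,\sum\beta_ny^n)$ on $|x|=1$ and $|y|=1$ lie in $\cH=W^{3/2,2}(S^1,\C^m)^2$. Let $\Pi$ be the projection which keeps $\alpha_n$ for $n\ge0$ and $\beta_n$ for $n>0$. Denote its image by $\cH_+$, and put
\[
\cG_t=(\cF,\Pi\tr):\cX_t\longrightarrow\cY_t\times\cH_+ .
\]

\begin{proposition}\label{uniform}
There are $\delta,\epsilon,\epsilon_0,C>0$, independent of $t$, with the following properties.
\begin{enumerate}
\item On the $\delta$-ball of $\cX_t$ we have $\|d\cG_t^{-1}\|\le C$ and $\|u-u'\|\le C\|\cG_t(u)-\cG_t(u')\|$.
\item For $\|\xi\|<\epsilon$ this ball contains a unique $u_{t,\xi}$ with $\cG_t(u_{t,\xi})=(0,\xi)$, and $\|u_{t,\xi}\|\le C\|\xi\|$.
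\item A $J$-holomorphic map on the doubled neck $\{xy=t,\ |x|,|y|\le2\}$ with $\sup|u|<\epsilon_0$ restricts to some $u_{t,\xi}$ with $\|\xi\|<\epsilon/2$.
\item For $t\neq0$, the map $\Psi(t,\xi)=\tr u_{t,\xi}$ is smooth and satisfies Lemma \ref{criterion}(a).
\end{enumerate}
The number $\epsilon$ may be taken arbitrarily small compared with $\delta$.
\end{proposition}

\begin{proof}
We first invert $d\cG_t(0)=(\bar D,\Pi\tr)$. Write $u=\sum u_n(s)e^{-in\theta}$. The equation $\bar Du=f$ reads $u_n'+nu_n=-2f_n$, with $u_n(0)$ prescribed for $n\ge0$ and $u_n(L)$ prescribed for $n<0$. For $n>0$,
\[
u_n(s)=e^{-ns}u_n(0)-2\int_0^se^{-n(s-s')}f_n(s')\,ds'.
\]
Since $w(s')/w(s)\le e^{|s-s'|/2}$, Young's inequality and the equation give, in $L^2$,
\[
n^2\|u_n/w\|+n\|u_n'/w\|+\|u_n''/w\|\le C\big(n\|f_n/w\|+\|f_n'/w\|+n^{3/2}|u_n(0)|\big).
\]
The case $n<0$ is symmetric. For $n=0$ we have $\sup|u_0|\le|u_0(0)|+2\|w\|_{L^2}\|f_0/w\|_{L^2}$, and $\|w\|_{L^2}$ is uniformly bounded. When $t=0$, the modes that are not prescribed are integrated from infinity, and continuity at the node fixes the zero mode on the second disc. So $d\cG_t(0)$ has a uniformly bounded inverse.

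The embedding $W^{1,2}\subset L^4$ is uniform on our cylinders. Hence $\cX_t$ is an algebra and $\cY_t$ is a module over it, with uniform constants. Likewise each derivative of $u\mapsto Q(u)$ is uniformly bounded on the unit ball of $\cX_t$. The quantitative inverse function theorem gives (1) and (2).

In (3), interior estimates for maps with small image give $|u|+|\nabla u|\le C\epsilon_0$ on $\cA_t$, and $\|\tr u\|\le C\epsilon_0$. Thus $\|Q(u)\bar D\bar u\|_{\cY_t}\le C\epsilon_0\|u\|_{\cX_t}$. The linear estimate now gives $\|u\|_{\cX_t}\le C\epsilon_0$, and (2) applies.

For (4), fix $t$ and a smooth $\chi(s)$ which is $0$ for $s\le1$ and $1$ for $s\ge2$. For small $h\in\C$, the map $s+i\theta\mapsto s+i\theta+h\chi(s)$ identifies $\cA_t$ with $\cA_{te^{-h}}$. It preserves $x$ near one end and $y$ near the other. It changes $\bar D$ only on $1\le s\le2$, by a term which is smooth in $h$ and independent of $t$. So the pull-back of $\cG_{te^{-h}}$ has uniformly bounded derivatives in $(h,u)$. The implicit function theorem gives (4).
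\end{proof}

\begin{theorem}\label{neck}
There is a smooth $\cH$-valued map $F$ such that $\Psi(t,\xi)=F(t,\tau(t),\xi)$ for all small $t$, including $t=0$, and all $\|\xi\|<\epsilon/2$. Moreover, as $(t,\xi)\to(0,\xi_0)$ the maps $u_{t,\xi}$ converge uniformly to $u_{0,\xi_0}$.
\end{theorem}

To prove this we construct approximate solutions on the union of all the necks.

\subsection{Functions with logarithms}

Let $\cA=\bigcup_{|t|\le t_0}\cA_t\subset\C^2$. For $j=1,2$, let $\cS^j$ be the Fr\'echet space of functions on $\cA$ with two properties. They are smooth where $|x|,|y|<1$. On each collar $\{\frac12\le|x|\le1\}$ and $\{\frac12\le|y|\le1\}$, they are smooth functions of $t$ with values in $W^{j,2}$ of the annulus. Values may be scalars, vectors or matrices. Let $\cS^j_k$ consist of the functions which vanish to order $k$ along both axes. For $v$ on $\cA_0$ put
\[
v^\sharp(x,y)=v(x,0)+v(0,y)-v(0,0).
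\]

Write $\ell_1=\log|x|$, $\ell_2=\log|y|$ and $\ell^c=\ell_1^{c_1}\ell_2^{c_2}$. For a monomial $\fm=x^p\bar x^qy^{p'}\bar y^{q'}$ set
\[
\mu(\fm)=\min(p,p')+\min(q,q').
\]
This is the number of factors $t$ or $\bar t$ in $\fm$. Let $\hat\cR_k$ be the space of formal series $\sum\fm\,P_\fm(\ell_1,\ell_2)$, where $P_\fm$ is a polynomial of degree at most $\mu(\fm)$, and only monomials with $p+q\ge k$ and $p'+q'\ge k$ occur. Let $\cR^j_k$ be the space of functions on $\cA\setminus\cA_0$ given by finite sums
\[
f=\sum_c\ell^cg_c,\qquad g_c\in\cS^j_{\max(k,|c|)},
\]
whose Taylor series $\hat f=\sum\ell^c\hat g_c$ at the origin lies in $\hat\cR_k$. The series $\hat f$ depends only on the function $f$, by uniqueness of asymptotic expansions. These spaces are stable under conjugation, and
\[
\cR^2_k\,\cR^j_l\subset\cR^j_{k+l},\qquad \bar D\cR^2_k\subset\cR^1_k,\qquad \varphi\,\cS^j_l\subset\cR^j_{k+l}
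\]
for every elementary monomial $\varphi$ of order $k$.

Let $k\ge1$ and $f\in\cR^j_k$. On $\cA_t$, the function $f$ and its cylindrical derivatives up to order $j$ are $O((|t|L)^k)$, pointwise off the collars and in $L^2$ on them. Since $\|1/w\|_{L^2}\le C|t|^{-1/4}$, we get
\begin{equation}\label{size}
\|f\|_{\cY_t}=O(|t|^{k-1/2})\quad(f\in\cR^1_k),\qquad \|f\|_{\cX_t}=O(|t|^{k-1/2})\quad(f\in\cR^2_k).
\end{equation}

Let $\cB_k$ be the space of finite sums $\sum_c(\log|t|)^ch_c(t)$, where $h_c$ is smooth, $\cH$-valued and vanishes to order $\max(k,c)$ at $0$. Then $\tr\cR^2_k\subset\cB_k$. Modulo $\cB_{k+1}$, an element of $\cB_k$ is a combination of elementary monomials of order $k$ with coefficients in $\cH$.

Call $\fm$ {\em resonant} if $q=q'$. Let $\hat{\mathcal I}\subset\hat\cR_0$ consist of the series with $\deg P_\fm<\mu(\fm)$ for every resonant $\fm$, where $\deg0=-\infty$. The next lemma is the reason why each logarithm comes with its own factor $t$ or $\bar t$.

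\begin{lemma}\label{ideal}
The space $\hat{\mathcal I}$ is an ideal of $\hat\cR_0$, and $\bar D\hat\cR_k=\hat\cR_k\cap\hat{\mathcal I}$. The operator $\bar D$ has a right inverse on this image which changes only the polynomials $P_\fm$.
\end{lemma}

\begin{proof}
We have $\mu(\fm_1\fm_2)\ge\mu(\fm_1)+\mu(\fm_2)$. If $\fm_1\fm_2$ is resonant, then either both factors are resonant, or their values of $q-q'$ are opposite and non-zero. In the second case the inequality is strict. Hence $\hat{\mathcal I}$ is an ideal.

On $P_\fm$ the operator $\bar D$ acts as $(q-q')+\frac12(\partial_{\ell_1}-\partial_{\ell_2})$. If $q\ne q'$, this is bijective on the polynomials of degree at most $\mu$. If $q=q'$, it maps them onto the polynomials of degree less than $\mu$.
\end{proof}

\subsection{Approximate solutions}

Write $u^\sharp=(u_{0,\xi})^\sharp$. By interior regularity, $u^\sharp$ stays in a bounded subset of $\cS^2$ for $\|\xi\|<\epsilon$. Also $\|u^\sharp\|_{\cX_t}\le C\|u_{0,\xi}\|_{\cX_0}$, which is less than $\delta/2$ once $\epsilon$ is small.

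\begin{proposition}\label{approx}
For every $n\ge0$ and $\|\xi\|<\epsilon$ there is $U\in u^\sharp+\cR^2_1$ such that
\[
\|u_{t,\xi}-U\|_{\cX_t}\le C_n|t|^{n+1/2}\qquad\text{for }0<|t|<t_n.
\]
The constants, the number of terms of $U$ and the bounds on its coefficients in $\cS^2$ are independent of $\xi$.
\end{proposition}

\begin{proof}
Let $\cF_*$ be obtained from $\cF$ by replacing $Q(U)$ with its Taylor polynomial of degree $2n$ at $u^\sharp$. Then $\cF_*(U)\in\cR^1_0$ for $U\in u^\sharp+\cR^2_1$. By Lemma \ref{ideal}, the Taylor series of $\cF_*(U)$ always lies in $\hat{\mathcal I}$. Let
\[
\sL V=\bar DV+Q(u^\sharp)\bar D\bar V+\big(dQ(u^\sharp)V\big)\bar D\bar u^\sharp .
\]
For $n,k\ge1$ and $V\in\cR^2_k$ we have
\begin{equation}\label{lin}
\cF_*(U+V)\equiv\cF_*(U)+\sL V\pmod{\cR^1_{k+1}},
\end{equation}
since every other term contains $V$ or its derivative, and a further factor of order at least one.

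We construct, for $k=1,\dots,n+1$, a function $U\in u^\sharp+\cR^2_1$ with
\begin{equation}\label{ind}
E:=\cF_*(U)\in\cR^1_k,\qquad \Pi\tr U-\xi\in\cB_k .
\end{equation}
For $k=1$ take $U=u^\sharp$; then $E$ vanishes on both axes. Assume \eqref{ind} for some $k\le n$.

{\em Step 1: the origin.} Let $Q_0=Q(u^\sharp(0,0))$, a small matrix. Write $\sL V=\bar D(V+Q_0\bar V)+\sL'V$. The map $V\mapsto V+Q_0\bar V$ is invertible. The operator $\sL'$ raises the degree in $(x,y)$, and it maps $\hat\cR_k$ into $\hat\cR_k\cap\hat{\mathcal I}$. Since $\hat E\in\hat\cR_k\cap\hat{\mathcal I}$, Lemma \ref{ideal} lets us solve $\sL\hat V=-\hat E$ in $\hat\cR_k$, one degree at a time.

Delete from $\hat V$ all terms which belong to $\hat\cR_{k+1}$. The remaining monomials have $\mu\le\min(p+q,p'+q')=k$, so only the powers $\ell^c$ with $|c|\le k$ remain. The coefficient of $\ell^c$ is a finite combination, with power series coefficients, of monomials with $p+q=p'+q'=k$. Applying Borel's lemma to these power series, we obtain $V\in\cR^2_k$ such that the Taylor series of $E'=E+\sL V$ lies in $\hat\cR_{k+1}$.

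{\em Step 2: the axes.} Write $E'=\sum\ell^cg_c$. The terms with $|c|>k$ lie in $\cR^1_{k+1}$. For $|c|\le k$, let $g_c^+$ be the part of degree $k$ in $(y,\bar y)$ of the Taylor expansion of $g_c$ along the $x$-axis. Define $g_c^-$ symmetrically.

By Step 1 the coefficients of $g_c^+$ are flat at $x=0$, and those of $g_c^-$ are flat at $y=0$. Therefore $g_c-g_c^+-g_c^-$ lies in $\cS^1_{k+1}$ and has the same Taylor series as $g_c$. In $\ell^cg_c^+$ substitute $y=t/x$ and $\ell_2=\log|t|-\ell_1$, and do the same on the other side. Flatness absorbs the negative powers of $x,\bar x$ and the powers of $\ell_1$. We obtain
\[
E'\equiv\sum_\varphi\varphi\cdot\big(f_\varphi^+(x)+f_\varphi^-(y)\big)\pmod{\cR^1_{k+1}},\qquad
\Pi\tr(U+V)-\xi\equiv\sum_\varphi\varphi\,\beta_\varphi\pmod{\cB_{k+1}}.
\]
Here $\varphi$ runs over the elementary monomials of order $k$, and $\beta_\varphi\in\cH_+$. The functions $f_\varphi^\pm$ are smooth in the open disc, flat at $0$, and of class $W^{1,2}$ up to the boundary. Together they define $f_\varphi\in\cY_0$.

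By Proposition \ref{uniform}(1) there is $v_\varphi\in\cX_0$ with
\[
d\cG_0(u_{0,\xi})v_\varphi=-(f_\varphi,\beta_\varphi).
\]
After division by $\bar x$ or $\bar y$, this is an elliptic equation with smooth data in each open disc, and $v_\varphi\in W^{1,4}$. So $v_\varphi$ is smooth there, and $v_\varphi^\sharp\in\cS^2$. Since $\bar D$ is tangent to the axes, $\sL v_\varphi^\sharp+f_\varphi^++f_\varphi^-$ vanishes on both of them. Each $\varphi$ is real and constant on the necks, so it commutes with $\sL$. By \eqref{lin}, the function $U+V+\sum\varphi\,v_\varphi^\sharp$ satisfies \eqref{ind} for $k+1$.

Every operation above takes bounded sets to bounded sets. For Borel's lemma this holds because one choice of cut-offs serves a coefficientwise bounded family of series. This gives the uniformity in $\xi$.

{\em Step 3: the error.} Take $U$ satisfying \eqref{ind} with $k=n+1$. By \eqref{size}, $\|U-u^\sharp\|_{\cX_t}=O(|t|^{1/2})$. So $U$ lies in the $\delta$-ball for small $t$, and $\|\cF(U)-\cF_*(U)\|_{\cY_t}=O(|t|^{n+1/2})$. Using \eqref{size} again, $\cG_t(U)=(0,\xi)+O(|t|^{n+1/2})$. Now apply Proposition \ref{uniform}(1).
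\end{proof}

\begin{proof}[Proof of Theorem \ref{neck}]
We have $\tr U\in\Psi(0,\xi)+\cB_1$. So Proposition \ref{approx} gives hypothesis (b) of Lemma \ref{criterion}, with constant term $\Psi(0,\xi)$. The coefficients do not depend on $n$, by uniqueness of expansions. Hypothesis (a) is Proposition \ref{uniform}(4). The last assertion follows from the case $n=0$ and from $\|u_{t,\xi}-u_{t,\xi_0}\|\le C\|\xi-\xi_0\|$.
\end{proof}

\subsection{The first logarithmic term}

We use the convention
\[
N(v,v')=[Jv,Jv']-J[Jv,v']-J[v,Jv']-[v,v'].
\]

\begin{proposition}\label{first}
Suppose that $u_{0,\xi}$ maps the node to $0$, with linear terms $a_+x$ and $a_-y$ on the two discs. Then
\[
\Psi(t,\xi)=\Psi(0,\xi)+\log|t|\cdot\tr(w_t^+,w_t^-)+O(|t|).
\]
Here $w_t^\pm$ are real linear in $t$ and solve the linearized equation on the two discs, and
\begin{equation}\label{jump}
w_t^-(0)-w_t^+(0)=\tfrac12\,\bar t\,N(a_+,a_-).
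\end{equation}
\end{proposition}

\begin{proof}
For $n=1$ the construction gives $U=u^\sharp+g_0+\ell_1g_1+\ell_2g_2$ with $g_i\in\cS^2_1$. Every Taylor monomial of $g_1$ and $g_2$ is divisible by $t$ or $\bar t$. So the part of $g_2$ linear in $(y,\bar y)$ along the $x$-axis has the form $w_t^+(x)=th(x)+\bar th'(x)$, with $h,h'$ smooth in the open disc. Define $w_t^-(y)$ from $g_1$ in the same way.

On any annulus $r\le|x|\le1$ we have $U=u_{0,\xi}+\log|t|\,w_t^++O(|t|)$ in $W^{2,2}$, and similarly on the other side. This gives the expansion of $\Psi$. Since $\cF(U)=O(|t|^{3/2})$, it also gives the linearized equations.

For vectors $\alpha,\beta$ put $\mathsf q(\alpha,\beta)=\sum\alpha^k\beta^l\,\partial_{\bar u_k}Q_l(0)$, where $Q_l$ is the $l$-th column of $Q$. The bundle $T^{0,1}$ is spanned by the fields $\partial_{\bar u_l}-\sum_jQ^j_l\partial_{u_j}$. On such fields $N$ is $-4$ times the $(1,0)$-part of the bracket. Hence
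\[
N(a_+,a_-)=4\big(\mathsf q(\bar a_+,\bar a_-)-\mathsf q(\bar a_-,\bar a_+)\big).
\]
The Taylor series of $\cF_*(U)\in\cR^1_2$ has no quadratic terms. We collect its terms in $xy$ and $\bar x\bar y$. From $\bar DU$ we get $\frac12(w_t^-(0)-w_t^+(0))$. The other quadratic terms come from
\[
\big(dQ(0)(a_+x+a_-y)\big)(\bar a_+\bar x-\bar a_-\bar y),
\]
which contributes $-\frac14\bar tN(a_+,a_-)$. This proves \eqref{jump}.
\end{proof}

\section{Virtual neighborhood technique for nodal curves}\label{s4}

\subsection{Local stabilizations}

A {\em nodal family} is a proper holomorphic family $\cC\to B$ of connected nodal curves over a complex manifold, with the following property. Near the nodes of each fibre it has the form $x_jy_j=t_j$, where the $t_j$ are part of a coordinate system on $B$. The singular fibres lie over a normal crossing divisor $\Delta$. Let $\cC^\circ$ be the complement of the nodes.

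Let $Y$ be an almost complex manifold. Let $P\to\cC$ be either $\cC\times Y$, or the bundle associated with a holomorphic $\C^*$-bundle and a pseudo-holomorphic $\C^*$-action on $Y$. For a section $v$ over a fibre $C_b$, the form $\dbar v$ is defined using holomorphic trivializations.

A {\em perturbation} is a linear map $\lambda$ from a finite dimensional real vector space $E$ to the smooth sections of $T^{*0,1}_{\cC/B}\otimes_\C T^{\rm vert}P$ over $P|_{\cC^\circ}$. We require these sections to vanish over a neighbourhood of the nodes in $\cC$. Let $\cZ$ be the space of triples $z=(b,v,e)$ with
\begin{equation}\label{pert}
\dbar v+\lambda(e)(v)=0 ,
\end{equation}
where $v$ is continuous on $C_b$ and smooth on its normalization. We give $\cZ$ the topology of uniform convergence. By elliptic regularity, convergence in $\cZ$ is $C^\infty$ on compact subsets of $\cC^\circ$.

Linearizing in $(v,e)$ gives a Fredholm operator $D_z:W^{1,4}\oplus E\to L^4$, where sections are continuous across the nodes. Call $z$ {\em regular} if $D_z$ is onto.

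A function of $(b,v,e)$ is {\em of finite type} if locally it is a smooth function of $b$, $e$ and finitely many values $v(q_i(b))$, where the $q_i$ are smooth local sections of $\cC^\circ$.

\begin{theorem}\label{local}
The regular locus $\cZ^{\rm reg}$ is open. It is a $\tau$-smooth manifold over $B$, whose charts are the maps $(b,\eta)$ with $\eta$ of finite type and $d\eta:\ker D_z\to\R^r$ bijective. The function $e$ and the evaluation map $\cZ^{\rm reg}\times_B\cC^\circ\to P$ are $\tau$-smooth.
\end{theorem}

\begin{proof}
Fix a regular point $z_0=(b_0,v_0,e_0)$. Since $\ker D_{z_0}$ is finite dimensional, there is an $\eta$ as in the statement at $z_0$. Fix any such $\eta$, and any compact $K\subset C_{b_0}\cap\cC^\circ$ which contains the points used by $\eta$.

Near each node trivialize $P$, and choose a chart of $Y$ as in Section \ref{s3}, centred at the value of $v_0$. Rescale $x_j$ and $y_j$ so that the doubled necks avoid $K$ and the support of $\lambda$, and so that $|v_0|<\epsilon_0/2$ on them. Let $\Sigma$ be the complement of the open necks. Trivialize this family of surfaces, and $P$ over it, smoothly near $b_0$. Do this compatibly with $x_j$, $y_j$ and the chosen trivializations near $\partial\Sigma$.

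Let $F_j$ be given by Theorem \ref{neck}. For $v\in W^{2,2}(\Sigma)$ near $v_0$ and {\em independent} variables $\tau_j\in\C$, put
\[
\Phi(b,\tau,v,e)=\Big(\dbar v+\lambda(e)(v),\ \big[(1-\Pi)\big(\tr_jv-F_j(t_j,\tau_j,\Pi\tr_jv)\big)\big]_j\Big).
\]
In the usual local trivialization, $\Phi$ is a smooth map of Banach spaces with values in $W^{1,2}(\Sigma)\times\prod_j\ker\Pi$.

By Proposition \ref{uniform}(3), a solution near $z_0$ restricts to a zero of $\Phi$ with $\tau_j=\tau(t_j)$. Conversely, such a zero extends over the necks by the maps $u_{t_j,\Pi\tr_jv}$. The extension is a continuous $W^{1,4}$ solution of \eqref{pert}, hence is smooth. By Theorem \ref{neck} this correspondence is a homeomorphism near $z_0$.

Let $\Phi'_z$ be the derivative of $\Phi$ in $(v,e)$ at such a solution $z$. Its second component vanishes on $\zeta$ exactly when $\zeta$ extends over the necks as a solution of the linearized equation. The extension is unique by Proposition \ref{uniform}(1). Hence $\ker\Phi'_z=\ker D_z$. We claim that $\Phi_z'$ is onto if and only if $D_z$ is.

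Suppose that $D_z$ is onto, and let $(f,h)$ be given. By the trace theorem there is $\zeta_1\in W^{2,2}(\Sigma)$ with boundary values $h$ and any prescribed normal derivative in $W^{1/2,2}$. Choose it so that $f_1=f-D_z\zeta_1$ vanishes on $\partial\Sigma$. Then $\Phi'_z\zeta_1=(f-f_1,h)$. The extension of $f_1$ by zero is of class $W^{1,2}$. A preimage of it under $D_z$ is of class $W^{2,2}$, and its restriction is mapped by $\Phi'_z$ to $(f_1,0)$.

Conversely, suppose that $\Phi'_z$ is onto. Let $f$ be smooth and supported away from the nodes. On each neck solve $D_z\zeta_j=f$ with $\Pi\tr\zeta_j=0$. Then solve $\Phi'_z(\zeta,\dot e)=(f|_\Sigma,[\tr\zeta_j]_j)$. After adding homogeneous solutions to the $\zeta_j$, the pieces agree on $\partial\Sigma$ and give a preimage of $f$. Such $f$ are dense and $D_z$ has closed range. This proves the claim.

It follows that $(\Phi'_z,d\eta)$ is invertible at $z_0$, and hence nearby. So all nearby points are regular, and $d\eta$ is bijective on their kernels. The implicit function theorem expresses the zeros of $\Phi$ as a smooth function $(v,e)(b,\tau,\eta)$. For every value of the parameters, $v$ solves \eqref{pert} on $\Sigma$. Interior regularity, applied to $v$ and to its parameter derivatives, shows that $v$ is jointly smooth in the parameters and the interior point.

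Now set $\tau_j=\tau(t_j)$. We find that $(b,\eta)$ is a chart near $z_0$, in which $e$ and the evaluation near $K$ are $\tau$-smooth. Since $K$ was arbitrary, every function of finite type is $\tau$-smooth in this chart near $z_0$. Since $z_0$ and $\eta$ were arbitrary, any two charts are compatible.
\end{proof}

Note that $\lambda$ can always be enlarged so that a given solution is regular. Indeed, smooth forms supported away from the nodes span the cokernel, and they extend from the graph of $v$ to compactly supported sections over $P|_{\cC^\circ}$.

\subsection{Framed stable maps}

We may assume that $\Mbar\neq\emptyset$. Choose an integral symplectic form $\Omega$ taming $J$, and a Hermitian line bundle $\cL\to X$ with a connection of curvature $-2\pi i\Omega$. For a stable map $(C,p_1,\dots,p_n,u)$, the holomorphic line bundle $\omega_C(\sum p_i)\otimes u^*\cL^3$ has positive degree on every component. Fix $\kappa$ so large that its $\kappa$-th power $M_u$ is very ample and has $H^1=0$, for every point of $\Mbar$. Put $d=\deg M_u$ and $R=d+1-g$.

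Let $B$ be the space of $n$-pointed connected nodal curves $C\subset\PP^{R-1}$ of genus $g$ and degree $d$ such that $H^1(C,\cO(1))=0$ and the coordinates form a basis of $H^0(C,\cO(1))$. The Euler sequence gives $H^1(C,T\PP^{R-1})=0$. So $B$ is smooth of complex dimension $R^2+4g-4+n$, and its universal curve $\cC$ is a nodal family; compare \cite{AMS2,HS}.

Let $P$ be the complement of the zero section in the line bundle
\[
\big(\omega_{\cC/B}(\textstyle\sum p_i)^{\kappa}\otimes\cO(-1)\big)\boxtimes\cL^{3\kappa}\longrightarrow\cC\times X .
\]
It is a bundle over $\cC$ of the kind considered above. Its fibre is $Y=\cL^{3\kappa}\setminus0$, with the almost complex structure defined by $J$ and the connection. The group $\mathbf G=GL(R,\C)$ acts on $B$, $\cC$ and $P$. Put $G=U(R)$.

A section $v$ of $P$ over $C_b$ is a map $u:C_b\to X$ together with an isomorphism $\cO(1)\to M_u$. The equation $\dbar v=0$ says that $u$ is $J$-holomorphic and that the isomorphism is holomorphic.

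Let $\mathfrak X$ be the space of pairs $(b,v)$ with $v$ continuous and $u_*[C_b]=A$. We metrize it by the distance in $B$ plus the Hausdorff distance between graphs. Let $Z\subset\mathfrak X$ be the set of solutions of $\dbar v=0$. Its points are the isomorphism classes of stable maps with a basis of $H^0(M_u)$. Thus the fibres of $Z\to\Mbar$ are the $\mathbf G$-orbits, and the stabilizers are the automorphism groups.

We use Gromov compactness in the following standard form \cite{FO,IS}.
\begin{enumerate}
\item[(i)] The space $\Mbar$ is compact and metrizable. A sequence converges if and only if its domains can be identified with fibres of a deformation of the limit domain, tending to the central fibre, so that the maps converge uniformly.
\item[(ii)] If two such convergent sequences are related by isomorphisms, then a subsequence of the isomorphisms converges to an isomorphism of the limits.
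\end{enumerate}
Statement (ii) is the separatedness of the Deligne--Mumford stack, applied after the domains are stabilized by the preimage of a transverse submanifold of codimension two.

\begin{lemma}\label{proper}
The space $Z$ is locally compact, the action of $\mathbf G$ on it is proper, and $Z\to\Mbar$ is continuous and open.
\end{lemma}

\begin{proof}
Near any point, $Z$ is the closed subset $e=0$ of a manifold $\cZ^{\rm reg}$. This gives local compactness. Continuity follows from (i). If $z_\nu$ and $\gamma_\nu z_\nu$ both converge, then by (ii) the matrices $\gamma_\nu$ relate two convergent sequences of bases, along a subsequence. So they subconverge in $\mathbf G$, and the action is proper.

For openness, let $u_\nu\to u$ as in (i). Fix a metric on the relative dualizing bundle of the deformation. Consider holomorphic sections $s_\nu$ of $M_{u_\nu}$ with $\sup|s_\nu|=1$. They subconverge away from the nodes. On a small neck, a fixed small multiple of $s_\nu$ is a pseudo-holomorphic map into a small ball of the total space of $\cL^{3\kappa}$. By Proposition \ref{uniform}(3) and Theorem \ref{neck}, the convergence is uniform there too.

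The limit is therefore a non-zero section of $M_u$, and it cannot vanish identically outside the necks. It follows that the supremum norm is bounded, uniformly in $\nu$, by the $L^2$ norm on the complement of the necks. Bases which are orthonormal for this $L^2$ norm subconverge uniformly to a basis of $H^0(M_u)$. The associated projective embeddings converge as well. So a subsequence of $u_\nu$ lifts to a convergent sequence in $Z$. Acting by a fixed element of $\mathbf G$, we can make the limit any given lift of $u$. This proves openness.
\end{proof}

\begin{lemma}\label{cutoff}
There is a function $\chi\ge0$ of finite type on an open neighbourhood $\mathfrak O$ of $Z$ in $\mathfrak X$ such that $\chi|_Z$ has compact support and is not identically zero on any orbit.
\end{lemma}

\begin{proof}
Given $z_0\in Z$, choose $r>0$ so that the closed $r$-ball about $z_0$ meets $Z$ in a compact set. For each $z\in Z$ at distance $r$ there is a function $\mathfrak X\to[0,1]$ of finite type which is $1$ at $z_0$ and vanishes near $z$. A finite product $f$ of these vanishes near all such $z$.

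Let $\chi_{z_0}$ be $f$ on the open $r$-ball and $0$ elsewhere. It is of finite type on a neighbourhood of $Z$. By Lemma \ref{proper} and compactness, the images of finitely many sets $Z\cap\{\chi_{z_0}>0\}$ cover $\Mbar$. Take the sum of these functions.
\end{proof}

\subsection{Global stabilization}

\begin{theorem}\label{global}
There are a $G$-equivariant perturbation $\lambda$, a $G$-invariant open set $\cT\subset\cZ^{\rm reg}$ and a map $\sigma:\cT\to\mathbf E=E\oplus\operatorname{Herm}(R)$ with all the properties stated in Theorem C.
\end{theorem}

\begin{proof}
For $z\in Z$ define
\[
h(z)=\int_{\mathbf G}\chi(\gamma^{-1}z)\,\gamma\gamma^*\,d\gamma ,
\]
using Haar measure. By Lemmas \ref{proper} and \ref{cutoff}, $h$ is continuous and positive definite. It satisfies $h(\gamma z)=\gamma h(z)\gamma^*$. So $Z_1=h^{-1}(I)$ meets each $\mathbf G$-orbit in exactly one $G$-orbit. The set $Z_1$ is compact, because it is the $G$-saturation of the image of $\operatorname{supp}\chi|_Z$ under $z\mapsto h(z)^{-1/2}z$. Therefore $Z_1/G\to\Mbar$ is a homeomorphism. The equivariance of $h$ also shows that the $\mathbf G$-stabilizer of a point of $Z_1$ lies in $G$.

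Each point of $Z_1$ is regular for some compactly supported perturbation. By the Peter--Weyl theorem, we can approximate it by sections which lie in a finite dimensional $G$-invariant space and are supported in a fixed compact invariant set. Regularity is open by Theorem \ref{local}. So a finite sum $E$ of such spaces makes all of $Z_1$ regular. Form $\cZ$ with this perturbation, in the class $A$. The action of $G$ on $\cZ^{\rm reg}$ is $\tau$-smooth, because the charts are of finite type and evaluation is $\tau$-smooth.

It remains to extend $h$. Let $Z'$ be a compact $G$-invariant neighbourhood of $Z_1$ in $Z$. By properness, the set of $\gamma$ for which $\gamma^{-1}Z'$ meets $\operatorname{supp}\chi|_Z$ is compact. Choose a left $G$-invariant function $\rho\in C_c^\infty(\mathbf G)$ equal to $1$ on this set. Let $\cT$ be a $G$-invariant open neighbourhood of $Z_1\times\{0\}$ in $\cZ^{\rm reg}$, so small that
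\begin{itemize}
\item $\cT\cap\{e=0\}\subset Z'$;
\item $\gamma^{-1}(b,v)\in\mathfrak O$ whenever $(b,v,e)\in\cT$ and $\gamma\in\operatorname{supp}\rho$;
\item all stabilizers are finite.
\end{itemize}
The last condition can be met because, for a compact group, nearby stabilizers are conjugate to subgroups of a given one. Define
\[
\sigma(b,v,e)=\Big(e,\ \int_{\mathbf G}\rho(\gamma)\,\chi\big(\gamma^{-1}(b,v)\big)\,\gamma\gamma^*\,d\gamma-I\Big).
\]
This map is $G$-equivariant. The integral equals $h$ where $e=0$, so $\sigma^{-1}(0)=Z_1$.

Locally the integrand is a smooth function of $\gamma$, $b$ and finitely many values $v\big(\gamma q_i(\gamma^{-1}b)\big)$. By Theorem \ref{local} it is $\tau$-smooth, with $\gamma$ as a parameter. Integrating the local smooth representatives against a partition of unity on $\mathbf G$ shows that $\sigma$ is $\tau$-smooth.

The pull-back of $T^{\rm vert}P$ is topologically $u^*TX\oplus\C$. By Riemann--Roch,
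\[
\dim\cT=2(R^2+4g-4+n)+2\big((m+1)(1-g)+c_1(A)\big)+\dim E .
\]
Subtracting $\dim G=R^2$ and $\dim\mathbf E=\dim E+R^2$ gives (2). The marked points lie in $\cC^\circ$, and the stabilization map factors through a holomorphic map on $B$. This gives (3). The last assertion is Proposition \ref{smoothing}.
\end{proof}

\section{Optimality and the Nijenhuis tensor}\label{s5}

\subsection{Failure of differentiability}

\begin{theorem}\label{lower}
Let $z_0=(b_0,v_0,e_0)\in\cZ$ have a node at which $N(a_+,a_-)\ne0$, where $N$ is the Nijenhuis tensor of $Y$. Choose neck coordinates $xy=t$ at this node as in the proof of Theorem \ref{local}. There is $c>0$ such that every $(b,v,e)\in\cZ$ near $z_0$ satisfies
\[
\sup|v-v_0|\ge c\,|t|\log(1/|t|),
\]
the supremum being taken over the annuli $\frac12\le|x|\le2$ and $\frac12\le|y|\le2$.
\end{theorem}

\begin{proof}
Write $\tr v=\Psi(t,\xi)$ and $\tr v_0=\Psi(0,\xi_0)$. Apply Proposition \ref{first} at $\xi_0$. A solution of the linearized equation on a disc with zero boundary values vanishes: extend it by zero and use unique continuation \cite[\S2.3]{MS}. So \eqref{jump} shows that the real linear map $t\mapsto\tr(w_t^+,w_t^-)$ is injective. Hence, for small $t$,
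\[
\|\Psi(t,\xi_0)-\Psi(0,\xi_0)\|\ge c\,|t|\log(1/|t|).
\]
The map $\Psi$ is uniformly Lipschitz in $\xi$, and $\xi-\xi_0=\Pi(\tr v-\tr v_0)$. So the left side is at most $C\|\tr v-\tr v_0\|$. Finally, $v-v_0$ satisfies a linear elliptic equation on the annuli, with coefficients uniformly bounded in $C^\infty_{\rm loc}$. Therefore $\|\tr v-\tr v_0\|\le C\sup|v-v_0|$.
\end{proof}

Suppose in addition that $z_0$ is regular, and take a chart $(b,\eta)$ with $r\ge1$. Vary $t$ alone. By $\tau$-smoothness and Theorem \ref{lower}, some real coordinate of some value $v(q)$ has a non-zero term linear in $\tau(t)$. Adding a small multiple of it to $\eta_1$ gives another chart, and the coordinate change is not Lipschitz in $t$. This confirms, for closed curves and non-integrable $J$, the expectation expressed in \cite{FOOO}.

\begin{theorem}\label{iff}
For $P=\cC\times X$ the following are equivalent.
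\begin{enumerate}
\item $J$ is integrable.
\item For every nodal family and every perturbation, $\cZ^{\rm reg}$ has a $C^\infty$ structure such that the projection to $B$ is a submersion and evaluation on $\cC^\circ$ is smooth.
\item The same holds with $C^1$ in place of $C^\infty$.
\end{enumerate}
For $X=\C\PP^2$ and any tame $J$, it suffices in {\rm (3)} to consider unperturbed curves of degree two over $B=\Mbar_{0,4}$.
\end{theorem}

\begin{proof}
The implication (1)$\Rightarrow$(2) is essentially \cite{RRS}. In holomorphic charts $Q=0$. So for $\xi=(\alpha,\beta)$ we have $u_{t,\xi}=\alpha(x)+\beta(y)$, and $F$ can be taken independent of $\tau$. The proof of Theorem \ref{local} then gives a smooth atlas. Clearly (2) implies (3).

Under (3), every regular point lies on a $C^1$ local section of $\cZ^{\rm reg}\to B$. Along it, $v-v_0=O(|b-b_0|)$ on the annuli. By Theorem \ref{lower}, $N(a_+,a_-)=0$ at every node of every regular solution.

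Suppose that $J$ is not integrable. By the Newlander--Nirenberg theorem, $N_p(a_+,a_-)\ne0$ for some point $p$ and vectors $a_\pm$. There are $J$-holomorphic discs through $p$ whose derivatives are small non-zero multiples of $a_\pm$. Extend smaller discs to a smooth map $u$ on a nodal fibre over $\Mbar_{0,4}$. The form $\dbar u$ vanishes near the node, so $u$ solves \eqref{pert} for some perturbation. After enlarging the perturbation, this solution is regular. This contradicts (3).

Now let $X=\C\PP^2$ and $N_p\neq0$. By Gromov \cite{Gr}, there are two distinct embedded $J$-holomorphic lines through $p$. They meet transversally, by positivity of intersections. Their tangent vectors form a complex basis of $T_pX$. Since $N$ is skew and antilinear in each variable, $N(a_+,a_-)\neq0$.

Mark two points on each line. The tangent and normal bundles of each line, twisted to impose vanishing at $p$, have degrees $1$ and $0$. Every real Cauchy--Riemann operator on a line bundle of degree at least $-1$ over a sphere is onto \cite{HLS}. So the line pair is a regular solution of the unperturbed equation, and (3) fails there.
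\end{proof}

\subsection{Failure of analyticity}

\begin{theorem}\label{diverge}
There is a real analytic almost complex structure near $0\in\C^4$, and there are arbitrarily small $\xi$, for which $\Psi(t,\xi)$ is not a real analytic function of $(t,\tau(t))$ near $t=0$.
\end{theorem}

\begin{proof}
Put $f(z)=z/(1-z)$. Choose $Q$ so that \eqref{CR} reads
\[
\bar Du_1=\bar Du_2=0,\qquad \bar Du_3=\bar u_2\,\bar D\bar u_1,\qquad \bar Du_4=f(u_3)\,\bar D\bar u_1 .
\]
Take $\xi=\big((ax,0,0,0),(0,ay,0,0)\big)$ with $a>0$ small. Direct substitution shows that
\[
u_1=ax,\qquad u_2=ay,\qquad u_3=-2a^2\bar t\,s,\qquad u_4=2a\,e^{s+i\theta}\int_s^Le^{-2s'}f(-2a^2\bar t\,s')\,ds'
\]
is a solution with $\Pi\tr u=\xi$. It is small on the doubled neck, so it equals $u_{t,\xi}$. The coefficient of $e^{i\theta}$ in $u_4$ on $|x|=1$ is
\[
2a\sum_{k=1}^n(-2a^2\bar t)^k\int_0^Ls^ke^{-2s}\,ds+O(|t|^{n+1}).
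\]
The last integral equals $k!/2^{k+1}$ plus $t\bar t$ times a polynomial in $L$. So the coefficient of the pure monomial $\bar t^k$ in the expansion is $(-1)^kk!\,a^{2k+1}$.

Among the monomials in $t,\bar t,\tau,\bar\tau$, only $\bar t^k$ restricts to $\bar t^k$ when $\tau=t\log|t|$. These numbers would therefore be Taylor coefficients of any $F$ representing $\Psi$. They grow faster than every geometric sequence, so $F$ is not analytic.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AMS1} M. Abouzaid, M. McLean and I. Smith, {\em Complex cobordism, Hamiltonian loops and global Kuranishi charts}, arXiv:2110.14320.
\bibitem{AMS2} M. Abouzaid, M. McLean and I. Smith, {\em Gromov--Witten invariants in complex and Morava-local $K$-theories}, arXiv:2307.01883.
\bibitem{Cas} R. Castellano, {\em Smoothness of Kuranishi atlases on Gromov--Witten moduli spaces}, arXiv:1511.04350.
\bibitem{CLW} B. Chen, A.-M. Li and B.-L. Wang, {\em Virtual neighborhood technique for pseudo-holomorphic spheres}, arXiv preprint, June 2013.
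\bibitem{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, {\em Exponential decay estimates and smoothness of the moduli space of pseudoholomorphic curves}, arXiv:1603.07026.
\bibitem{FO} K. Fukaya and K. Ono, {\em Arnold conjecture and Gromov--Witten invariant}, Topology 38 (1999), 933--1048.
\bibitem{Gr} M. Gromov, {\em Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985), 307--347.
\bibitem{HS} A. Hirschi and M. Swaminathan, {\em Global Kuranishi charts and a product formula in symplectic Gromov--Witten theory}, arXiv:2212.11797.
\bibitem{HLS} H. Hofer, V. Lizan and J.-C. Sikorav, {\em On genericity for holomorphic curves in four-dimensional almost-complex manifolds}, J. Geom. Anal. 7 (1997), 149--159.
\bibitem{HWZ} H. Hofer, K. Wysocki and E. Zehnder, {\em Applications of polyfold theory I: the polyfolds of Gromov--Witten theory}, Mem. Amer. Math. Soc. 248 (2017).
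\bibitem{IS} S. Ivashkovich and V. Shevchishin, {\em Gromov compactness theorem for stable curves}, arXiv:math/9903047.
\bibitem{LS} A.-M. Li and L. Sheng, {\em The exponential decay of gluing maps for $J$-holomorphic map moduli spaces}, arXiv:1506.06333.
\bibitem{MS} D. McDuff and D. Salamon, {\em $J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.
\bibitem{Pal} R. Palais, {\em On the existence of slices for actions of non-compact Lie groups}, Ann. of Math. 73 (1961), 295--323.
\bibitem{Pard} J. Pardon, {\em Representability in non-linear elliptic Fredholm analysis}, arXiv:2401.00184.
\bibitem{Park} B. Parker, {\em Holomorphic curves in exploded manifolds: regularity}, arXiv:0902.0087.
\bibitem{RRS} J. Robbin, Y. Ruan and D. Salamon, {\em The moduli space of regular stable maps}, Math. Z. 259 (2008), 525--574.
\bibitem{Ru} Y. Ruan, {\em Virtual neighborhoods and pseudo-holomorphic curves}, Turkish J. Math. 23 (1999), 161--231.
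\bibitem{Sie} B. Siebert, {\em Gromov--Witten invariants of general symplectic manifolds}, arXiv:dg-ga/9608005.
\bibitem{Sw} M. Swaminathan, {\em Rel-$C^\infty$ structures on Gromov--Witten moduli spaces}, J. Symplectic Geom. 19 (2021), 413--473.
\end{thebibliography}

\end{document}
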